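\documentclass[10pt]{amsart}
\usepackage{amssymb}
\title{Denominators and Twists of Formality Morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\mathrm{L}_{\infty}$ morphisms, deformation quantization,
positive characteristic.}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bt}{\boldsymbol{t}}
\newcommand{\T}{\mathcal{T}_{\mathrm{poly}}}
\newcommand{\D}{\mathcal{D}_{\mathrm{poly}}}
\newcommand{\hD}{\widehat{\mathcal{D}}_{\mathrm{poly}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\hG}{\widehat{\mathcal{G}}}
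\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Li}{\mathrm{L}_{\infty}}
\newcommand{\QS}{Q^{\mathrm{S}}}
\newcommand{\QG}{Q^{\mathrm{G}}}
\newcommand{\QM}{Q^{\mathrm{min}}}
\newcommand{\hot}{\,\widehat{\otimes}\,}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\begin{abstract}
We construct a rational formality morphism for poly differential
operators with explicitly bounded denominators. It can be twisted by every
Maurer-Cartan solution in an explicit non-archimedean ball. Over an
arbitrary base ring we determine the exact order to which twisting is
possible. In characteristic $p$, a Poisson structure on affine space can
always be quantized modulo $\hbar^{p+1}$, but not always modulo
$\hbar^{p+2}$.
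\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $\K$ be a commutative ring and $\bt = (t_1, \ldots, t_n)$. Write
$\T(\K[\bt])$ and $\D(\K[\bt])$ for the DG Lie algebras of poly
derivations and of poly differential operators. Differential operators are
meant in Grothendieck's sense, so they include the divided powers
$D^{[\nu]}$ of the derivatives $D_i := \partial / \partial t_i$. For
$\K \supset \mathbb{R}$, Kontsevich \cite{Ko} constructed an $\Li$
quasi-isomorphism between these algebras. Yekutieli
\cite[Theorem 0.1]{Ye} proved that it can be twisted by any Maurer-Cartan
(MC) solution $\omega \in A^1 \hot \T^0(\K[[\bt]])$, where $A$ is a
complete super-commutative DG algebra in degrees $\geq 0$, and that the
twist is again a quasi-isomorphism.

The restriction on $\omega$ makes the twisting series finite. Our aim is to
twist by general $\omega$, and over general $\K$, by controlling
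denominators. Define
\[ W_N := 2^{\lfloor N/2 \rfloor} \prod_{p \text{ prime}}
p^{\sum_{e \geq 0} \lfloor N / (p^e (p-1)) \rfloor} . \]
Thus $W_0, W_1, W_2, W_3 = 1, 2, 48, 96$, and only primes $p \leq N+1$
divide $W_N$. Let $\iota$ be the integral form of the
Hochschild-Kostant-Rosenberg (HKR) map:
\[ \iota(c \, D_{i_1} \wedge \cdots \wedge D_{i_m}) :=
c \, D_{i_1} \otimes \cdots \otimes D_{i_m}
\quad \text{for } i_1 < \cdots < i_m . \]

\begin{thm} \label{thmA}
There is an $\Li$ quasi-isomorphism
$\U : \T(\Q[\bt]) \to \D(\Q[\bt])$ whose Taylor coefficients
$\partial^k \U$ have these properties.
\begin{enumerate}
\item $\partial^1 \U = \iota$, and for $k \geq 2$ the operator
$\partial^k \U$ vanishes when all its arguments are vector fields.
\item $W_{k-1} \, \partial^k \U = \sum_{\sigma \in \Sym_k} u_k \circ \sigma$,
where $u_k$ is a poly differential operator with constant coefficients,
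defined over $\Z$.
\end{enumerate}
\end{thm}

So a prime $p$ does not occur in a denominator before the $p$-th
coefficient. For $n \geq 2$ it cannot be postponed further (Corollary
\ref{cor:sharp}).

Call a $\Z$-graded super-commutative DG algebra $C$ with an action of the
operators $D^{[\nu]}$ a {\em $D$-algebra}. It has DG Lie algebras $\T(C)$
and $\D(C)$. For $C = A \hot \K[[\bt]]$ these are the algebras of
\cite{Ye}. If $C$ is Banach, we write $\hD(C)$ for the completion of
$\D(C)$. Precise definitions are in Sections \ref{sec1} and \ref{sec5}.

\begin{thm} \label{thmB}
Let $\K$ be a field of characteristic $0$ with a non-archimedean absolute
value, possibly trivial. Let $r := 1$, $|p|^{p/(p-1)^2}$ or $|2|^{5/2}$,
according as the residue characteristic is $0$, an odd prime $p$, or $2$.
Let $C$ be a Banach $D$-algebra over $\K$, and let $\omega$ be any MC
solution in $\T(C)$ with $\| \omega \| < r$. Then the series
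\[ \omega' := \sum_{k \geq 1} \tfrac{1}{k!} (\partial^k \U)(\omega^k) ,
\qquad
(\partial^j \U_{\omega})(\alpha) := \sum_{k \geq 0} \tfrac{1}{k!}
(\partial^{j+k} \U)(\omega^k \wedge \alpha) \]
converge, $\omega'$ is an MC solution, and
\[ \U_{\omega} : \T(C)_{\omega} \to \hD(C)_{\omega'} \]
is an $\Li$ quasi-isomorphism with bounded Taylor coefficients. The map
$\partial^1 \U_{\omega}$ is a homotopy equivalence.
\end{thm}

Yekutieli's statement is contained in the case of the trivial absolute
value (Corollary \ref{cor:Ye}). The new content is in residue
characteristic $p$. For instance, when $p$ is odd, every Poisson bracket on
$\Z_p \langle \bt \rangle$ has a star product that converges at
$\hbar = p$.

Over an arbitrary ring the answer is exact. In the next theorem $C$ ranges
over $D$-algebras over $\K$, $\fa$ over DG ideals of $C$ stable under the
$D^{[\nu]}$, and $\omega$ over MC solutions in $\fa \T(C)$. A
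{\em quantization} of $\omega$ is an MC solution $\omega'$ in $\D(C)$ with
$\omega' \equiv \iota(\omega)$ modulo $\fa^2$.

\begin{thm} \label{thmC}
Let $\K$ be a commutative ring, $m \geq 1$ and $n \geq 3$. The following
are equivalent.
\begin{enumerate}
\item[(i)] $(m-1)!$ is invertible in $\K$.
\item[(ii)] Whenever $\fa^{m+1} = 0$, every $\omega$ has a quantization.
\item[(iii)] Whenever $\fa^m = 0$, every $\omega$ has a quantization
$\omega'$ admitting a quasi-isomorphism of complexes
$\T(C)_{\omega} \to \D(C)_{\omega'}$ congruent to $\iota$ modulo $\fa$.
\end{enumerate}
Condition \textup{(i)} implies the others for every $n$, and
\textup{(iii)} implies \textup{(i)} also for $n = 2$.
\end{thm}

We recall what was known. The hypothesis $\K \supset \mathbb{R}$ has been
weakened to characteristic $0$: see Tamarkin \cite{Ta}, Calaque and Van den
Bergh \cite{CV} (who include the properties needed for twisting and
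globalization), and Dolgushev \cite{Do}. Given these, Theorem \ref{thmB} in
residue characteristic $0$ is a routine extension of \cite{Ye}. Banks,
Panzer and Pym \cite{BPP} expressed Kontsevich's integrals as integer
combinations of multiple zeta values. We know of no earlier bound on the
denominators of a rational formality morphism. In characteristic $p$,
Bezrukavnikov and Kaledin \cite{BK} studied quantizations of symplectic
varieties with a restricted structure. Condition (iii) is parallel to the
fact that the HKR spectral sequence has no differentials before page $p$
\cite{Mu}, and can have one on that page \cite{ABM}.

The work closest to ours is that of Alekseev, Podkopaeva and \v{S}evera
\cite{APS}. They bounded the denominators of Drinfeld associators by taking
fixed points of Galois elements and then gluing over all primes. Section
\ref{sec4} follows their strategy, and for odd $p$ our exponents are those
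of their $p$-adic associators. The Grothendieck-Teichm\"uller action was
used to prove formality of the little disks operad by Petersen \cite{Pe},
and partial formality modulo $p$ in \cite{CH} and \cite{BH}. The last paper
raises the prospect of a version of Kontsevich's theorem in positive
characteristic. Our main construction makes a Galois element act on
$\D(\Z_p[\bt])$ itself, by an $\Li$ automorphism with no denominators. It
does not use any earlier formality theorem.

Two things are not achieved here. First, we do not find the best growth rate
of the denominators. For odd $p$ and $n \geq 2$, the infimum of the $c$ for
which the $p$-part of $W_{k-1}$ can be replaced by
$p^{\lfloor c(k-1) \rfloor}$ is only shown to lie between $1/(p-1)$ and
$p/(p-1)^2$. Second, $\U$ is not $\mathrm{GL}_n$-equivariant, so the results
apply to varieties only in \'etale coordinates.

Section \ref{sec1} sets up $\Li$ morphisms as formal series, in a way that
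keeps track of integrality. Section \ref{sec2} builds an operad that
contains the Gerstenhaber operations and carries a Galois action. Section
\ref{sec3} extracts the automorphism, and Section \ref{sec4} linearizes it
to prove Theorem \ref{thmA}. Twists are treated in Section \ref{sec5}, and
the counterexamples in Section \ref{sec6}.

\section{Admissible Operators and Formal Series} \label{sec1}

Throughout, unspecified signs follow the Koszul rule.

Let $\Omega^m$ be the free abelian group on the operators
$D^{[\nu_1]} \otimes \cdots \otimes D^{[\nu_m]}$, with
$\nu_s \in \mathbb{N}^n$. Such an operator has degree $m$ and {\em weight}
$\sum |\nu_s|$. Let $E^m := \bigwedge^m (\bigoplus_i \Z D_i)$, of degree
and weight $m$. The Hochschild differential $\d$ preserves
$\Omega = \bigoplus \Omega^m$ and the weight. Weight by weight, $\Omega$ is
dual to the bar complex for $\operatorname{Tor}^{\Z[\bt]}(\Z, \Z)$. Hence
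$\iota : E \to \Omega$ is a quasi-isomorphism. A complex of finitely
generated free abelian groups with free cohomology splits, so we may fix
weight preserving maps $\pr : \Omega \to E$ and $h : \Omega \to \Omega$,
of degrees $0$ and $-1$, with
\begin{equation} \label{eq:contr}
\pr \iota = 1, \quad 1 - \iota \pr = \d h + h \d, \quad
\pr \d = 0, \quad \pr h = 0, \quad h \iota = 0, \quad h^2 = 0 .
\end{equation}
Note that $h(\Omega^1) = 0$, since $\pr$ is injective on $\Omega^0$.

\begin{dfn}
A {\em $D$-algebra} over $\K$ is a $\Z$-graded super-commutative unital DG
$\K$-algebra $C$ (odd elements have square zero), with $\K$-linear
operators $D^{[\nu]}$ of degree $0$ that commute with $\d$ and satisfy
$D^{[0]} = 1$,
\[ D^{[\nu]}(c c') = \sum_{\mu + \mu' = \nu} D^{[\mu]}(c) D^{[\mu']}(c') ,
\qquad
D^{[\mu]} D^{[\nu]} = \tbinom{\mu + \nu}{\nu} D^{[\mu + \nu]} . \]
We put $\T(C) := (C \otimes_{\Z} E)[1]$ and
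$\D(C) := (C \otimes_{\Z} \Omega)[1]$.
\end{dfn}

Examples are $\K[\bt]$, \'etale algebras over it, and $A \hot \K[[\bt]]$.

\begin{dfn}
Let $M, N \in \{ E, \Omega \}$, and let $R$ be a commutative ring. An
{\em admissible operator} of arity $k$ over $R$ is a family $u$ of maps
$u_{\nu_1, \ldots, \nu_k} : M^{\otimes k} \to R \otimes N$, all of the same
degree, where $u_{\nu_1, \ldots, \nu_k}$ lowers the weight by
$\sum |\nu_i|$. For a $D$-algebra $C$ over $R$ it acts by the finite sum
\[ u(c_1 \otimes e_1, \ldots, c_k \otimes e_k) := \sum \pm
D^{[\nu_1]}(c_1) \cdots D^{[\nu_k]}(c_k) \otimes
u_{\nu_1, \ldots, \nu_k}(e_1, \ldots, e_k) . \]
\end{dfn}

An admissible operator is determined by its action for $C = R[\bt]$, that
is, on the complexes
\[ T := R[\bt] \otimes E , \qquad B := R[\bt] \otimes \Omega , \]
which are graded by the number of arguments. Composites of admissible
operators are admissible, by a formula independent of $C$. The maps in
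(\ref{eq:contr}) are admissible. So are the braces
$f\{g_1, \ldots, g_r\}$, the signed sums of all order preserving insertions
of the $g_i$ into $f$. The Gerstenhaber bracket is the commutator of
$f\{g\}$, and $\pr [\iota -, \iota -]$ is the Schouten bracket. These make
$\D(C)$ and $\T(C)$ into DG Lie algebras.

Now let $\PP$ be any DG operad. We form the completed free $\PP$-algebra
$\prod_{k \geq 1} \PP(k)_{\Sym_k}$ on a variable $x$ of cohomological
degree $2$. Its elements are {\em series} $F = \sum_k F_k(x, \ldots, x)$.
We write $F \circ G$ for substitution of a degree $2$ series $G$, and $L_G$
for the derivation sending $x$ to a series $G$.

\begin{dfn}
A {\em structure} is a series $Q = \sum_{k \geq 2} Q_k$ of degree $3$ with
$(\d + L_Q)^2 = 0$, that is, $\d Q + L_Q Q = 0$. A {\em morphism}
$F : Q \to Q'$ is a series of degree $2$ with
\begin{equation} \label{eq:mor}
\d F + L_Q F = Q' \circ F .
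\end{equation}
It is an {\em isotopy} if $F_1 = x$.
\end{dfn}

Thus $Q_k$ and $F_k$ have homological degrees $2k-3$ and $2k-2$ in
$\PP(k)_{\Sym_k}$. Morphisms compose by substitution. A structure can be
transported along any series whose linear term is an invertible cycle, by
conjugating $\d + L_Q$. Transport along $x + f$, with $f$ of arity
$k \geq 2$, adds $\d f$ to $Q_k$ and does not change the lower terms.

\begin{lem} \label{lem:obs}
\begin{enumerate}
\item If a map of DG operads $\PP' \to \PP$ induces surjective
quasi-isomorphisms $\PP'(k)_{\Sym_k} \to \PP(k)_{\Sym_k}$ for $k \geq 2$,
then every structure in $\PP$ lifts to $\PP'$.
\item If $\mathrm{H}_{2k-3}(\PP(k)_{\Sym_k}) = 0$ for all $k \geq 3$, then
any two structures in $\PP$ with homologous quadratic terms are isotopic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Q'$ be a series lifting the given structure, and put
$\delta := \d + L_{Q'}$. Suppose $\delta^2 x$ vanishes below arity $k$, and
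let $o$ be its term of arity $k$. The arity $k$ part of
$\delta(\delta^2 x) = \delta^2(\delta x)$ says $\d o = 0$. Moreover $o$
lies in the kernel of $\PP'(k)_{\Sym_k} \to \PP(k)_{\Sym_k}$, which is
acyclic. So we can remove $o$ by changing $Q'_k$ within this kernel, and
continue.

(2) If two structures agree below arity $k$, their terms of arity $k$
differ by a cycle. By hypothesis it is a boundary $\d f$. Transport one of
them along $x + f$, and continue. The composite of these isotopies
stabilizes in each arity.
\end{proof}

We apply this language to admissible operators over $R = \Q$ or $\Q_p$,
allowing also series from $T$ to $B$. Here symmetrization identifies $F_k$
with a symmetric operator $\partial^k F$, such that
$F_k(x, \ldots, x) = \frac{1}{k!} (\partial^k F)(x^k)$. Structures and
morphisms are then the usual $\Li$ structures and morphisms on $T[1]$ and
$B[1]$. The two DG Lie structures are
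\[ \QG := - x\{x\} \ \text{ on } B, \qquad
\QS := \pr \circ \, \QG \circ \iota \ \text{ on } T . \]
Both are admissible over $\Z$. Over any $D$-algebra, the MC equation means
$\d \omega = \QG(\omega)$, respectively $\d \omega = \QS(\omega)$.

\begin{dfn}
A series over $R$ is {\em defined over} a subring $R_0$ if each $F_k$ is
the class of an admissible operator over $R_0$.
\end{dfn}

This property is preserved by substitution, by the derivations $L$, and by
inverting isotopies. For source $T$ and fixed arity and degree, the terms
defined over $\Z$ form a lattice in a finite dimensional $\Q$-vector space.
Its $p$-adic completion consists of the terms defined over $\Z_p$.

A term $F_k$ defined over $R_0$ can be evaluated on an element $y$ of
degree $2$ in $C \otimes E$, for any $D$-algebra $C$ over $R_0$. The value
does not depend on the representing operator. Indeed, $k!$ times the value
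does not, and it suffices to treat the case where $C$ is the free
super-commutative $R_0$-algebra on the divided derivatives of the
coefficients of $y$, which is torsion free. If
$\mathcal{E} := \d F + L_Q F - Q' \circ F$, and $F'(y)$ is the derivative
of $F$ at $y$, then the chain rule gives, arity by arity,
\begin{equation} \label{eq:chain}
\d(F(y)) - Q'(F(y)) = F'(y)\bigl(\d y - Q(y)\bigr) + \mathcal{E}(y) .
\end{equation}

\section{Braids and Operations on Cochains} \label{sec2}

In this section and the next we fix a prime $p$ and
$\lambda \in \Z_p^{\times}$.

Let $\G$ be the operad of parenthesized braids \cite[Chapter 6]{Fr}. The
objects of the groupoid $\G(k)$ are parenthesized orderings of
$\{1, \ldots, k\}$, and the morphisms are braids between the underlying
orderings. The operad is generated by the braiding $\tau : 12 \to 21$ and
the associativity morphism. Let $\hG$ be its profinite completion. The
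group $\Sym_k$ acts freely on the objects of $\hG(k)$, and the quotient is
equivalent to the profinite braid group $\widehat{\mathrm{Br}}_k$. We need
two known facts.

\begin{enumerate}
\item[(a)] For every $\hat{\lambda} \in \widehat{\Z}^{\times}$ there is a
continuous automorphism $\phi$ of the operad $\hG$ that fixes the objects,
sends $\tau$ to $\tau (\tau^2)^{(\hat{\lambda} - 1)/2}$, and multiplies the
associativity morphism by an element of the closed commutator subgroup of
the profinite pure braid group. It is given by any element of
$\operatorname{Gal}(\overline{\Q}/\Q)$ with cyclotomic character
$\hat{\lambda}$. See \cite[Section 4]{Dr}, \cite{Ih}, and for this
formulation \cite{Ho}.
\item[(b)] The continuous homology
$\mathrm{H}_i(\widehat{\mathrm{Br}}_k, \Z_p)$ vanishes for $i \geq k$.
Indeed, $\mathrm{Br}_k$ is torsion free, and has a finite index subgroup
that is an iterated extension of $k-1$ finitely generated free groups. So
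it has cohomological dimension at most $k-1$ \cite[VIII.2--3]{Bn}, and the
same cohomology with finite coefficients as its completion
\cite[I.2.6]{Se}. Now apply Pontryagin duality.
\end{enumerate}

Choose $\phi$ with $\hat{\lambda}$ lifting $\lambda$. For a braid $g$ and
$i \neq j$, let $\rho(g)_{ij}$ be the number of times strand $i$ passes
over strand $j$ from left to right, minus the number of times it does so
from right to left. Put $\rho(g)_{ii} := 0$. In a {\em positive} crossing
the left strand passes over the right one. So $\rho(\tau) = e_{12}$ and
$\rho(\tau^2) = e_{12} + e_{21}$, in terms of matrix units.

Matrices over $\Z_p$ with zero diagonal form an operad in abelian groups:
$M \circ_i M'$ is obtained by repeating the $i$-th row and column of $M$
and inserting $M'$ as the diagonal block. The map $\rho$ is a map of
operads, and extends continuously to $\hG$. For an object $o$, let
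$\epsilon(o)_{ij}$ be $1$ if $i$ precedes $j$ in $o$, and $0$ otherwise.
Then $\epsilon$ too respects operad composition. For $g : o \to o'$ we have
\begin{equation} \label{eq:rho}
\rho(\phi(g)) = \lambda \rho(g) + \tfrac{\lambda - 1}{2}
\bigl( \epsilon(o') - \epsilon(o) \bigr) .
\end{equation}
It is enough to check this on the generators. On the associativity morphism
both sides vanish, and on $\tau$ both are
$\frac{\lambda+1}{2} e_{12} + \frac{\lambda-1}{2} e_{21}$.

Write $[m] := \{0, \ldots, m\}$. The next operads are colored by the
integers $m \geq 0$.

\begin{dfn}
The profinite groupoid $\X(m_1, \ldots, m_k; m)$ has as objects the triples
$(o, u, v)$. Here $o$ is an object of $\G(k)$, and $u$ and $v$ are families
of arbitrary maps $u_i : [m_i] \to [m]$ and $v_i : [m_i] \to \Z_p^k$, where
the $i$-th coordinate of $v_i$ is zero. The morphisms are
\[ g : (o, u, v) \to (o', u, v - \rho(g)) , \qquad
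g : o \to o' \text{ in } \hG(k) . \]
A matrix is added to $v$ by adding its $i$-th row to every value of $v_i$.

The composite $(o, u, v) \circ_i (o', u', v')$ has first entry
$o \circ_i o'$. An old input $j \neq i$ keeps $u_j$ and $v_j$, with the
$i$-th coordinate of $v_j$ repeated. A new input $l$ gets
$u_i \circ u'_l$, and $v_i \circ u'_l$ with its $i$-th coordinate replaced
by $v'_l$. Morphisms are composed in the operad $\hG$.
\end{dfn}

This is a colored operad in profinite groupoids, since
$(v + M) \circ_i (v' + M') = v \circ_i v' + M \circ_i M'$. By
(\ref{eq:rho}) it has the automorphism
\[ \Phi(o, u, v) := \bigl( o, u, \lambda v - \tfrac{\lambda-1}{2}
\epsilon(o) \bigr) , \qquad \Phi(g) := \phi(g) . \]

To let $\X$ act on cochains, identify
$D^{[\nu_1]} \otimes \cdots \otimes D^{[\nu_m]}$ with its symbol
$\prod_s (z_s - z_{s-1})^{\nu_s} / \nu_s!$, a translation invariant
polynomial in $n$-vectors $z_0, \ldots, z_m$. For $f_i \in \Omega^{m_i}$
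and auxiliary $n$-vectors $a_i$, define
\begin{equation} \label{eq:act}
\begin{gathered}
(o,u,v)(e^{a_1 \cdot \bt} f_1, \ldots, e^{a_k \cdot \bt} f_k) :=
e^{(a_1 + \cdots + a_k) \cdot \bt}
\prod\nolimits_i f_i(z^i_0, \ldots, z^i_{m_i}) , \\
z^i_s := z_{u_i(s)} + \sum\nolimits_j v_i(s)_j \, a_j .
\end{gathered}
\end{equation}
Divided power polynomials are stable under products and $\Z_p$-linear
substitutions. So the coefficients of $\prod a_j^{\nu_j} / \nu_j!$ in the
product over $i$ define an admissible operator over $\Z_p$, which depends
polynomially on $v$. Substituting one such formula into another gives the
composition rule of $\X$. Adding a matrix to $v$ does not change the
operator, by translation invariance; in particular isomorphic objects act
equally. Let $S$ multiply the weight $w$ part of $B$ by $\lambda^w$, that
is, substitute $\lambda z$ for $z$. Then for every object $\xi$,
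\begin{equation} \label{eq:S}
S\bigl( \Phi(\xi)(f_1, \ldots, f_k) \bigr) = \xi(S f_1, \ldots, S f_k) .
\end{equation}

We next relate $\X$ to the usual operations on Hochschild cochains, as
encoded in \cite{MS} and \cite{BB}. Let $\LL(m_1, \ldots, m_k; m)$ be the
set of words in which each $i \in \{1, \ldots, k\}$ occurs $m_i + 1$ times,
a letter $y$ occurs $m$ times, and there is no subsequence $ijij$ with
$i \neq j$ in $\{1, \ldots, k\}$. The occurrences of $i$, numbered from
$0$, stand for the brackets and commas of a cochain $f_i$. For example
$1y12y21$ is $f_1(y, f_2(y))$. To form $w \circ_i w'$, cut $w'$ at its
letters $y$, and substitute the pieces for the successive occurrences of
$i$. We say $j$ is {\em nested} in $i$ if $iji$ is a subsequence; then all
the letters $j$ lie between two consecutive letters $i$.

For a word $w$ define:
\begin{itemize}
\item $\sigma(w)$, the ordering of $1, \ldots, k$ by first occurrence;
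\item $u(w)_i(s)$, the number of letters $y$ before occurrence $s$ of $i$;
\item $v(w)_i(s)_j$, which for $j \neq i$ is $1$ if the first $j$ lies
between occurrences $0$ and $s$ of $i$, and is $0$ in all other cases.
\end{itemize}
Clearly $u$ respects composition. Recall that between two orderings there
is a unique positive braid in which any two strands cross at most once. Let
$c(w, w')$ be this braid from $\sigma(w) \circ_i \sigma(w')$ to
$\sigma(w \circ_i w')$.

\begin{lem} \label{lem:cocycle}
We have $v(w) \circ_i v(w') = v(w \circ_i w') + \rho(c(w, w'))$. For a
composite of three words, the product of the two braids $c$ that occur (the
first one cabled or padded by identity strands) does not depend on the
order of the two compositions.
\end{lem}

\begin{proof}
The relative position of two old letters, or of two new letters, is
unchanged in $w \circ_i w'$. Let $j$ be old and $l$ new. If $j$ is not
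nested in $i$, then $l$ is placed relative to $j$ exactly as $i$ was.
Neither the order of the pair nor its entries in $v$ differ.

Suppose $j$ is nested in $i$. Then $l$ precedes $j$ in
$\sigma(w) \circ_i \sigma(w')$, and the $(j, l)$ entries vanish on both
sides. The $(l, j)$ entry of $v(w) \circ_i v(w')$ at $s$ is $1$ iff $j$
comes before occurrence $s$ of $l$. It exceeds the same entry of
$v(w \circ_i w')$ by $1$ if $j$ comes before the first $l$, and equals it
otherwise. The first case is exactly the one in which $l$ passes over $j$
in $c(w, w')$. This proves the formula.

We have also seen that strands cross in $c(w, w')$ only if they come from a
nested pair of $w$, and are not nested in $w \circ_i w'$. So in a composite
$(w \circ w') \circ w''$ no pair of strands crosses in both braids. The
same holds for $w \circ (w' \circ w'')$, where the first braid only crosses
strands within the inserted block, and the second never does. Each product
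is thus a positive braid with at most one crossing per pair, and is
determined by its endpoints.
\end{proof}

Let $\LL'$ be the following resolution of $\LL$, in the spirit of
Fiedorowicz's braided operads \cite{Fi}. Its objects are triples
$(w, o, \beta)$, with $o$ an object of $\G(k)$ and $\beta$ a braid from $o$
to $\sigma(w)$. There is exactly one morphism between two objects with the
same $w$, and no others. Put
\[ (w, o, \beta) \circ_i (w', o', \beta') :=
\bigl( w \circ_i w', \, o \circ_i o', \,
c(w, w') \cdot (\beta \circ_i \beta') \bigr) . \]
By Lemma \ref{lem:cocycle} this is a colored operad in groupoids, and we
have operad maps
\[ \LL \leftarrow \LL' \to \X . \]
The second sends $(w, o, \beta)$ to $(o, u(w), v(w) + \rho(\beta))$, and
the morphism $(w, o, \beta) \to (w, o_1, \beta_1)$ to
$\beta_1^{-1} \beta$.

In all three operads the unary operations form sets, which contain the
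cofaces $d^s : [m] \to [m+1]$. By (\ref{eq:act}) these act as the
Hochschild cofaces. The word for the insertion of $f_2$ into slot $s$ of
$f_1$ acts by
\[ f_1(z_0, \ldots, z_{s-1}, z_{s+m_2-1} + a_2, \ldots, z_m + a_2) \,
f_2(z_{s-1}, \ldots, z_{s+m_2-1}) . \]
Evaluating on exponential functions shows that this is the usual insertion.

Finally we pass to DG operads with one color. Let $\mathcal{Y}$ be $\LL$,
$\LL'$ or $\X$. Write $\mathrm{N}_e$ for the normalized $e$-chains of the
nerve, over $\Z_p$. For a profinite groupoid we use completed chains, that
is, $\Z_p$-valued measures on the set of simplices. In homological degree
$i$ put
\[ \Tot \mathcal{Y}(k)_i := \prod_{m \geq 0} \
\bigoplus_{e + m_1 + \cdots + m_k = i + m}
\mathrm{N}_e \bigl( \mathcal{Y}(m_1, \ldots, m_k; m) \bigr) . \]
The inner sums are finite. Composition uses the shuffle map, is zero when
colors do not match, and counts color $m$ as degree $m$ for signs. The
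differential is the simplicial boundary plus the commutator with the unary
element $\sum \pm d^s$ that represents the Hochschild differential.

The DG operad $\Tot \X$ acts on $B$ by admissible operators over $\Z_p$. A
$0$-chain acts by integrating (\ref{eq:act}), and higher chains act by
zero. Formula (\ref{eq:S}) remains valid for $\xi \in \Tot \X$.

\begin{lem} \label{lem:hom}
\begin{enumerate}
\item The maps $\Tot \LL'(k)_{\Sym_k} \to \Tot \LL(k)_{\Sym_k}$ are
surjective quasi-isomorphisms.
\item The homology of $\Tot \X(k)_{\Sym_k}$ is
$\mathrm{H}_*(\widehat{\mathrm{Br}}_k, \Z_p)$, and $\Phi$ acts on it
through $\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
These complexes are complete for the decreasing filtration by $m$. So a
filtered map is a quasi-isomorphism if it is one for each fixed $m$.

(1) The fibers of $\LL' \to \LL$ are contractible groupoids, and $\Sym_k$
permutes the words freely. Fix $m$ and filter by $\sum m_i$.

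(2) Fix $m$, and let $Z := [m] \times \Z_p^{k-1}$. A simplex in the nerve
of $\X$ is a simplex in the nerve of $\hG(k)$ together with the initial
$(u, v)$, which is a point of $\prod_i Z^{m_i + 1}$. Precomposition with a
coface deletes an entry of one of these tuples. The complex of measures on
the sets $Z^{j+1}$, $j \geq 0$, with the alternating sum of deletions,
contracts continuously onto $\Z_p$ by inserting a fixed point of $Z$. Take
the completed tensor product of $k$ such contractions, and filter by $e$.
As $\Sym_k$ acts freely on the objects of $\hG(k)$, we conclude that the
augmentation is a quasi-isomorphism from the $m$-th column onto
$\mathrm{N}_*(\hG(k) / \Sym_k)$.

Under these augmentations, postcomposition with any coface becomes the
identity. So the maps between successive columns become
$0, \pm 1, 0, \pm 1, \ldots$, and only the column $m = 0$ contributes. The
augmentations intertwine $\Phi$ and $\phi$.
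\end{proof}

\section{The Weight Automorphism} \label{sec3}

\begin{thm} \label{thm:aut}
The structure $\QG$ on $B$ has an automorphism $\Theta$, defined over
$\Z_p$, with linear term $\lambda^{-1} S$. The operator $\partial^2 \Theta$
vanishes on pairs of vector fields.
\end{thm}

\begin{proof}
The series $Q := -x\{x\}$ makes sense in $\Tot \LL$. Gerstenhaber's proofs
\cite{Ge} of the Leibniz and Jacobi identities only rearrange words. They
show that the symmetrizations of $\d Q$ and $L_Q Q$ vanish in $\Tot \LL$.
Since $\Sym_k$ permutes words freely, symmetrization is injective on
coinvariants, so $Q$ is a structure. Lift it to $\Tot \LL'$ by Lemmas
\ref{lem:obs}(1) and \ref{lem:hom}(1), and let $\tilde{Q}$ be the image of
the lift in $\Tot \X$. It acts on $B$ as $\QG$.

The series $\lambda^{-1} x$ is a morphism from $\tilde{Q}$ to
$\lambda^{-1} \tilde{Q}(\lambda x)$. The latter structure has quadratic
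term $\lambda \tilde{Q}_2$. This is homologous to $\Phi(\tilde{Q}_2)$,
because $\phi$ acts on $\mathrm{H}_1(\widehat{\mathrm{Br}}_2, \Z_p)$ by
$\lambda$. For $k \geq 3$ we have $2k - 3 \geq k$, so fact (b) and Lemma
\ref{lem:hom}(2) allow us to apply Lemma \ref{lem:obs}(2). We obtain a
morphism $F : \tilde{Q} \to \Phi(\tilde{Q})$ in $\Tot \X$ with linear term
$\lambda^{-1} x$. On $B$, the map $S$ is a morphism
$\Phi(\tilde{Q}) \to \tilde{Q}$ by (\ref{eq:S}). Put
$\Theta := S \circ F$.

Consider vector fields $e^{a_i \cdot \bt} \ell_i$, $i = 1, 2$, with linear
symbols $\ell_i$. An object of $\X(1, 1; 0)$ sends them to a constant
multiple of $e^{(a_1 + a_2) \cdot \bt} \ell_1(a_2) \ell_2(a_1)$. This is
unchanged when the two fields are exchanged. Vector fields are odd in $B$,
so its graded symmetrization is zero.
\end{proof}

We move $\Theta$ to cohomology. By the homotopy transfer theorem
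\cite[Section 10.3]{LV}, the recursion
\[ I = \iota + h \circ \QG \circ I , \qquad
\QM := \pr \circ \, \QG \circ I \]
defines a structure $\QM$ on $T$ and a morphism $I : \QM \to \QG$. The
formulas show that both are defined over $\Z$, and that $\QM_2 = \QS$. As
$h(\Omega^1) = 0$, the operator $\partial^2 I$ vanishes on pairs of vector
fields. We need an integral form of the uniqueness of minimal models.

\begin{lem} \label{lem:min}
Let $Q$ be a structure on $T$, and $G : Q \to \QG$ a morphism with linear
term $\iota$, both defined over $\Z_p$. Then there is an isotopy
$J : Q \to \QM$, defined over $\Z_p$, with $J_2 = \pr G_2$.
\end{lem}

\begin{proof}
Let $\mu$ be the multiplication of $\Z_p[\bt]$, so $\d = [\mu, -]$.
Equation (\ref{eq:mor}) says that $G$ is an MC solution in the complete DG
Lie algebra of series from $T$ to $B$, with differential $\d + L_Q$. For a
series $\xi$ of Lie degree $0$, define $G'$ recursively in the arity by
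\[ \sum_{r \geq 0} (\mu + G')\{ \underbrace{\xi, \ldots, \xi}_{r} \}
= \mu + G + \xi\{\mu + G\} - L_Q \xi . \]
This is the gauge action: it transports the curved $\mathrm{A}_{\infty}$
structure $\mu + G$ along the $\mathrm{A}_{\infty}$ isomorphism $1 + \xi$
(see \cite[Section 4]{DSV}). So $G'$ is again a morphism $Q \to \QG$. The
formula has no denominators. If $\xi$ has arity $k$, then $G' = G - \d \xi$
up to terms of higher arity.

Suppose $G$ agrees with $I$, and $Q$ with $\QM$, below arity $k \geq 2$.
Subtracting the arity $k$ parts of the two morphism equations gives
$\d(G_k - I_k) = \iota(\QM_k - Q_k)$. Applying $\pr$ shows that both sides
vanish. Hence $G_k - I_k = \iota \psi + \d \xi$, where
$\psi := \pr(G_k - I_k)$ and $\xi := h(G_k - I_k)$ are defined over $\Z_p$.
Replace $G$ by $G' \circ (x + \psi)^{-1}$, and $Q$ by its transport along
$x + \psi$. Now the agreement holds through arity $k$. Let $J$ be the
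composite of the isotopies $x + \psi$ for $k = 2, 3, \ldots$. Since
$\pr I_2 = 0$, we get $J_2 = \pr G_2$.
\end{proof}

Let $\Lambda$ be the automorphism of $T$ that multiplies $T^m$ by
$\lambda^{m-1}$.

\begin{cor} \label{cor:aut}
The structure $\QM$ has an automorphism $\Gamma$, defined over $\Z_p$, with
linear term $\Lambda$, and with $\partial^2 \Gamma$ vanishing on pairs of
vector fields.
\end{cor}

\begin{proof}
We have $\lambda^{-1} S \iota = \iota \Lambda$. Apply the lemma to the
transport of $\QM$ along $\Lambda$ and to
$G := \Theta \circ I \circ \Lambda^{-1}$, and put
$\Gamma := J \circ \Lambda$. The last assertion follows from the same
property of $\Theta$ and $I$.
\end{proof}

\section{The Rational Formality Morphism} \label{sec4}

The definition of $W_N$ gives
\begin{equation} \label{eq:W}
W_M W_N \mid W_{M+N} , \qquad N! \mid W_N .
\end{equation}
Call a series $F$ over $\Q_p$ {\em $p$-bounded} if $W_{k-1} F_k$ is defined
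over $\Z_p$ for all $k$. By (\ref{eq:W}), a composite of $p$-bounded series
is $p$-bounded.

\begin{lem} \label{lem:lin}
For every prime $p$ there is a $p$-bounded isotopy $\Psi : \QS \to \QM$
over $\Q_p$, with $\partial^2 \Psi$ vanishing on pairs of vector fields.
\end{lem}

\begin{proof}
Let $\lambda$ be a primitive root modulo $p^2$ if $p$ is odd, and
$\lambda := 3$ if $p = 2$. For odd $p$, $p^{e+1}$ divides $\lambda^i - 1$
iff $p^e(p-1)$ divides $i$. For $p = 2$, the valuation of $\lambda^i - 1$
is $1$ for odd $i$, and $2 + \operatorname{ord}_2(i)$ for even $i$. In both
cases $W_N$ and $\prod_{i=1}^N (\lambda^i - 1)$ have the same $p$-adic
valuation.

Take $\Gamma$ from Corollary \ref{cor:aut}. We solve
$\Gamma \circ \Psi = \Psi \circ \Lambda$ with $\Psi_1 = x$. Since $\Psi_k$
lowers degree by $2k-2$, we have
$\Psi_k \circ \Lambda = \lambda^{k-1} \Lambda \circ \Psi_k$. So in arity
$k$ the equation is
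\[ (\lambda^{k-1} - 1) \, \Lambda \circ \Psi_k =
\sum_{r \geq 2} \ \sum_{k_1 + \cdots + k_r = k}
\Gamma_r(\Psi_{k_1}, \ldots, \Psi_{k_r}) . \]
It determines $\Psi_k$. On the right $\sum (k_i - 1) \leq k - 2$. By
induction and (\ref{eq:W}), $W_{k-2}$ times the right side is defined over
$\Z_p$. Thus $\Psi$ is $p$-bounded. The case $k = 2$ gives the assertion on
vector fields.

Let $Q$ be the transport of $\QM$ along $\Psi^{-1}$. Then
$\Lambda = \Psi^{-1} \circ \Gamma \circ \Psi$ is an automorphism of $Q$. As
$Q_k$ lowers degree by $2k-3$, this says $(\lambda^{k-2} - 1) Q_k = 0$.
Hence $Q = Q_2$, and $Q_2 = \QS$ because $T$ has zero differential.
\end{proof}

\begin{lem} \label{lem:glue}
There is a single isotopy $\Psi : \QS \to \QM$ over $\Q$ that has the
properties in Lemma \textup{\ref{lem:lin}} for all $p$.
\end{lem}

\begin{proof}
Suppose we have isotopies $\Psi^{(p)}$ as in that lemma, whose terms below
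arity $k$ are rational and independent of $p$. This holds for $k = 2$.
Since $\d = 0$ on $T$, the arity $k+1$ part of (\ref{eq:mor}) says that
$\psi = \Psi^{(p)}_k$ solves an equation
\[ L_{\QS} \psi - L_{\psi} \QS = b , \]
where $b$ is rational and independent of $p$. For $k = 2$ we add the linear
condition on vector fields. This is a finite dimensional linear system over
$\Q$. It is solvable over $\Q_p$, so it has a rational solution $\psi_0$.

Let $Z$ be the lattice of solutions of the homogeneous system that are
defined over $\Z$. The difference $\Psi^{(p)}_k - \psi_0$ lies in
$Z \otimes \Q_p$ for all $p$. By $p$-boundedness it lies in
$Z \otimes \Z_p$ for almost all $p$. The Chinese remainder theorem gives a
rational solution $\psi$ with
$z_p := \psi - \Psi^{(p)}_k \in Z \otimes \Z_p$ for every $p$.

The derivation $L_{z_p}$ commutes with $L_{\QS}$, so $\exp(L_{z_p})(x)$ is
an automorphism of $\QS$. Its terms have arities $r(k-1) + 1$ and
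denominators $r!$, so it is $p$-bounded by (\ref{eq:W}). Replace
$\Psi^{(p)}$ by $\Psi^{(p)} \circ \exp(L_{z_p})(x)$. The lower terms are
unchanged, and the term of arity $k$ becomes $\psi$. Continue, and let
$\Psi$ be the series of the resulting rational terms.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thmA}}]
Put $\U := I \circ \Psi$, with $\Psi$ from Lemma \ref{lem:glue}. This is a
morphism $\QS \to \QG$ with linear term $\iota$. It is $p$-bounded for all
$p$, so $W_{k-1} \U_k$ is defined over $\Z$, which is property (2). Both
$\partial^2 I$ and $\partial^2 \Psi$ vanish on pairs of vector fields,
hence so does $\partial^2 \U$. For $k \geq 3$, the value of
$\partial^k \U$ on vector fields lies in $\D^{1-k} = 0$.
\end{proof}

\section{Twists} \label{sec5}

\begin{dfn}
A $D$-algebra $C$ over a non-archimedean valued field is {\em Banach} if
each $C^i$ is complete for an ultrametric norm, with
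$\| c c' \| \leq \| c \| \| c' \|$ and $\| D^{[\nu]} c \| \leq \| c \|$,
and $\d$ is bounded uniformly in $i$. We give each graded piece of $\T(C)$
and $\D(C)$ the maximum norm of the coefficients in the standard bases of
$E$ and $\Omega$. The completion $\hD(C)$ is taken degree by degree.
\end{dfn}

Admissible operators over $\Z$ then have norm at most $1$.

\begin{proof}[Proof of Theorem \textup{\ref{thmB}}]
By the definition of $W_N$ we have $|W_N| \geq r^N$. Theorem \ref{thmA}(2)
shows that $W_{j+k-1}$ times
$\frac{1}{k!} (\partial^{j+k} \U)(\omega^k \wedge \alpha_1 \wedge \cdots
\wedge \alpha_j)$ is a signed sum of values of $u_{j+k}$, one for each way
of placing the $\alpha_i$ among the copies of $\omega$. Therefore
\[ \bigl\| \tfrac{1}{k!} (\partial^{j+k} \U)
(\omega^k \wedge \alpha_1 \wedge \cdots \wedge \alpha_j) \bigr\|
\leq r^{1-j} \bigl( \| \omega \| / r \bigr)^k
\prod\nolimits_i \| \alpha_i \| . \]
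So the series converge to bounded operators. Moreover
$\| \omega' \| \leq \| \omega \| < 1$ and
$\| \partial^1 \U_{\omega} - \iota \| \leq \| \omega \| / r < 1$.

Apply (\ref{eq:chain}) to $F = \U$, for which $\mathcal{E} = 0$. Taking
$y = \omega$ shows that $\omega' = \U(\omega)$ is an MC solution. Next take
$y = \omega + \sum_{i=1}^j \varepsilon_i \alpha_i$, where the
$\varepsilon_i$ are closed parameters of square zero and suitable degrees.
The coefficient of $\varepsilon_1 \cdots \varepsilon_j$ is the $j$-th
$\Li$ identity for $\U_{\omega}(x) = \U(\omega + x) - \U(\omega)$, with the
twisted differentials. The estimate above justifies rearranging the sums.

The maps (\ref{eq:contr}) contract $\hD(C)$ onto $\T(C)$. The perturbation
$\delta := [\omega', -]$ satisfies $\| \delta h \| < 1$. By the
perturbation lemma \cite{Cr}, $\pr' := \pr (1 + \delta h)^{-1}$ is a
homotopy equivalence from $\hD(C)_{\omega'}$ to $\T(C)$ with a perturbed
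differential. The chain map $\pr' \circ \, \partial^1 \U_{\omega}$ differs
from the identity of $\T(C)$ by an operator of norm less than $1$. So it is
an isomorphism, and $\partial^1 \U_{\omega}$ is a homotopy equivalence.
\end{proof}

\begin{cor} \label{cor:Ye}
Let $\K$ be a commutative $\Q$-algebra, and let $A$ be a $\Z$-graded
complete super-commutative unital DG algebra in the category of dir-inv
$\K$-modules of \cite{Ye}. Let
\[ \omega \in \bigl( A^1 \hot \T^0(\K[[\bt]]) \bigr) \oplus
\bigl( A^2 \hot \T^{-1}(\K[[\bt]]) \bigr) \]
be an MC solution. Then the sums in Theorem \textup{\ref{thmB}} are finite,
and give a continuous $A$-multilinear $\Li$ quasi-isomorphism
\[ \bigl( A \hot \T(\K[[\bt]]) \bigr)_{\omega} \to
\bigl( A \hot \D(\K[[\bt]]) \bigr)_{\omega'} . \]
If the second component of $\omega$ is zero, then
$\omega' = (\partial^1 \U)(\omega)$.
\end{cor}

\begin{proof}
Give $\Q$ the trivial absolute value. On $C := A \hot \K[[\bt]]$ put
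$\| c \| := 2^{-i}$ for nonzero $c \in C^i$. Then
$\| \omega \| \leq \frac{1}{2}$. A nonzero element of degree $N$ in $\D(C)$
has norm at least $2^{-N-1}$, so $\hD(C) = \D(C)$. Apply Theorem
\ref{thmB}. Since $E^m = 0$ for $m > n$, the terms of
$\partial^j \U_{\omega}$ with $k > j(n-2) + 2$ vanish. Each Taylor
coefficient is thus a finite sum of products of the continuous $A$-linear
operators $D^{[\nu]}$, with coefficients in $C$. The last assertion is
Theorem \ref{thmA}(1).
\end{proof}

\begin{rem}
With a trivial absolute value no bound on denominators is needed, so this
argument applies to Kontsevich's own morphism as well. The factor
$1/(j+k)!$ printed in \cite[Theorem 0.1]{Ye} should be $1/k!$, as in the
definition of twists in Section 3 of that paper; compare the case
$\omega = 0$.
\end{rem}

\begin{exa}
Let $p$ be odd, let $C := \Q_p \langle \bt \rangle$ be the Tate algebra,
and let $\pi$ be any Poisson structure on $\Z_p \langle \bt \rangle$. As
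$p/(p-1)^2 < 1$, Theorem \ref{thmB} applies to $\omega := p \pi$. We get an
associative product $f \star g := fg + \omega'(f, g)$ on
$\Z_p \langle \bt \rangle$, with
$f \star g - g \star f \equiv p \{f, g\}$ modulo $p^2$. Its Hochschild
complex $\hD(C)_{\omega'}$ computes the Poisson cohomology of $(C, \pi)$.
For $p = 2$ one can take $\omega := 8 \pi$.
\end{exa}

We turn to arbitrary base rings.

\begin{lem} \label{lem:trunc}
Let $F$ be a series from $T$ to $B$, defined over $R_0$, with linear term
$\iota$. Suppose it satisfies the equation of a morphism $\QS \to \QG$
through arity $m$. Then conditions \textup{(ii)} and \textup{(iii)} of
Theorem \textup{\ref{thmC}} hold for every $R_0$-algebra $\K$.
\end{lem}

\begin{proof}
The error $\mathcal{E}$ in (\ref{eq:chain}) is defined over $R_0$ and
starts in arity $m+1$. So $\mathcal{E}(\omega)$ has coefficients in
$\fa^{m+1}$, and $\mathcal{E}'(\omega)$ has coefficients in $\fa^m$. If
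$\fa^{m+1} = 0$, then $\omega' := F(\omega)$ is a quantization. If
$\fa^m = 0$, then the derivative of (\ref{eq:chain}) at $\omega$ says that
$F'(\omega) : \T(C)_{\omega} \to \D(C)_{\omega'}$ is a chain map. It
preserves the finite $\fa$-adic filtration, and induces the homotopy
equivalence $1 \otimes \iota$ on each graded piece.
\end{proof}

\begin{prop} \label{prop:pos}
In Theorem \textup{\ref{thmC}}, condition \textup{(i)} implies
\textup{(ii)} and \textup{(iii)}, for every $n$.
\end{prop}

\begin{proof}
Take $\Psi$ from Lemma \ref{lem:glue}, and let
$\bar{\Psi} := x + \sum_{2 \leq k < m} \Psi_k$. This series is defined over
$\Z[1/(m-1)!]$. Because $T$ has zero differential, $\Psi_m$ does not enter
equation (\ref{eq:mor}) in arity $m$. So $\bar{\Psi}$ satisfies that
equation through arity $m$. Apply Lemma \ref{lem:trunc} to
$I \circ \bar{\Psi}$.
\end{proof}

\section{Obstructions in Characteristic $p$} \label{sec6}

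In this section $\Bbbk$ is an algebraically closed field of characteristic
$p$. Let $O$ be obtained from $\Bbbk[\bt]$ or $\Bbbk[[\bt]]$ by inverting
$t_1 \cdots t_n$, and let $O^p$ be its subring of $p$-th powers. Put
$\theta_i := t_i D_i$. Choose $\kappa_2, \ldots, \kappa_n \in \Bbbk$
linearly independent over $\mathbb{F}_p$, and define
\[ \pi^0 := \sum_{j \geq 2} \kappa_j \, \theta_1 \wedge \theta_j
\quad (n \geq 2), \qquad
\pi^1 := \pi^0 + t_2^p \, \theta_2 \wedge \theta_3 \quad (n \geq 3) . \]
Write either one as $\pi = \sum_{i<j} \pi_{ij} \theta_i \wedge \theta_j$,
with $(\pi_{ij})$ alternating. The $\theta_i$ commute and kill the
$\pi_{ij}$, so $\pi$ is a Poisson structure with polynomial coefficients.

Consider the commuting derivations
$H_i := t_i^{-1} \{t_i, -\} = \sum_j \pi_{ij} \theta_j$. We have
$O = \bigoplus_a O^p \bt^a$, with $a \in \{0, \ldots, p-1\}^n$, and $H_i$
multiplies $O^p \bt^a$ by $\sum_j \pi_{ij} a_j$. For $a = 0$ all these
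factors vanish. For $a \neq 0$ the factor of $H_1$ is in $\Bbbk^{\times}$,
unless $a_2 = \cdots = a_n = 0$, in which case that of $H_2$ is. So the
Koszul complex of the $H_i$ is exact on every summand with $a \neq 0$. It
follows that:
\begin{enumerate}
\item[(K1)] The Poisson center of $O$ is $O^p$.
\item[(K2)] $O^p \cap \sum_i H_i(O) = 0$.
\item[(K3)] If $H_i e_{jl} - H_j e_{il} + H_l e_{ij} = 0$ for all
$i < j < l$, then there are $f_i \in O$ with
$e_{ij} - (H_i f_j - H_j f_i) \in O^p$ for all $i < j$.
\end{enumerate}

By a {\em deformation of $\pi$ modulo $\hbar^N$} we mean an associative
$\Bbbk[\hbar]$-algebra structure on $O[\hbar]/(\hbar^N)$ that reduces to
$O$, and has $[F, G] \equiv \hbar \{f, g\}$ modulo $\hbar^2$. Here lower
case letters denote reductions modulo $\hbar$. A deformation has a unit,
and lifts of units are units. Since
$\operatorname{ad}(G^p) = \operatorname{ad}(G)^p$, we have
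\begin{equation} \label{eq:p}
[G^p, F] \equiv \hbar^p \, \{g, -\}^p (f) \pmod{\hbar^{p+1}} .
\end{equation}

\begin{prop} \label{prop:center}
In a deformation of $\pi^0$ modulo $\hbar^{p+1}$, no central element
reduces to $t_1^p$.
\end{prop}

\begin{proof}
Suppose $Z$ is one, and let $X$ lift $t_1$. We claim that for
$1 \leq r \leq p-1$ we can write
\[ Z = X^p + \sum_{0 < s < r} \hbar^s G_s^p + \hbar^r Y . \]
This is clear for $r = 1$. Given such an expression, (\ref{eq:p}) yields
$\hbar^p \{t_1, -\}^p(f) + \hbar^r [Y, F] = 0$ for all $F$. If $r < p-1$,
then $y$ is Poisson central, so $y \in O^p$ by (K1), and we can increase
$r$. For $r = p-1$ we get $\{t_1, -\}^p(f) + \{y, f\} = 0$. With $f = t_2$
this reads $\kappa_2^p t_1^p = H_2(y)$, contradicting (K2).
\end{proof}

\begin{prop} \label{prop:noquant}
The Poisson structure $\pi^1$ has no deformation modulo $\hbar^{p+2}$.
\end{prop}

\begin{proof}
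Suppose it has one. For lifts $X_i$ of $t_i$, let $\gamma_i$ be conjugation
by $X_i$, and put $c_{ij} := X_i X_j X_i^{-1} X_j^{-1}$ for $i < j$.
Reversing the order of the factors of $X_i X_j X_l$ in two ways gives
\begin{equation} \label{eq:HW}
c_{ij} \, \gamma_j(c_{il}) \, c_{jl} =
\gamma_i(c_{jl}) \, c_{il} \, \gamma_l(c_{ij}) \qquad (i < j < l) .
\end{equation}
We show that for $2 \leq r \leq p$ the lifts can be chosen so that
\begin{equation} \label{eq:form}
c_{ij} = 1 + \sum_{0 < s < r} \hbar^s G_{ij,s}^p + \hbar^r E_{ij} ,
\qquad g_{ij,1}^p = \pi_{ij} .
\end{equation}
For $r = 2$ any lifts will do. Assume (\ref{eq:form}) holds for $r$. By
(\ref{eq:p}) the $c_{ij}$ commute with each other modulo $\hbar^{r+2}$, and
\[ \gamma_l(c_{ij}) \equiv c_{ij} + \hbar^{r+1} H_l e_{ij}
- \hbar^{p+1} b_{l,ij} \pmod{\hbar^{r+2}} , \]
where $b_{l,ij} := t_l^{-1} \{g_{ij,1}, -\}^p (t_l)$. So (\ref{eq:HW}) gives
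\begin{equation} \label{eq:cocycle}
H_i e_{jl} - H_j e_{il} + H_l e_{ij} =
\begin{cases}
0 & \text{if } r < p , \\
b_{i,jl} - b_{j,il} + b_{l,ij} & \text{if } r = p .
\end{cases}
\end{equation}

If $r < p$, take $f_i$ from (K3). Replace $X_i$ by $Y_i X_i$, where
$Y_i := 1 - \hbar^{r-1} F_i$. The new commutator is
\[ Y_i \, \gamma_i(Y_j) \, c_{ij} \, \gamma_j(Y_i)^{-1} Y_j^{-1} \equiv
c_{ij} - \hbar^r (H_i f_j - H_j f_i) \pmod{\hbar^{r+1}} , \]
so (\ref{eq:form}) holds for $r+1$.

Now let $r = p$ and $(i,j,l) = (1,2,3)$. The elements $g_{12,1}$ and
$g_{13,1}$ are constants, and $g_{23,1} = t_2$. Since $H_2 t_2 = 0$ and
$H_2 t_1 = -\kappa_2 t_1$, the right side of (\ref{eq:cocycle}) is
$t_1^{-1} (t_2 H_2)^p (t_1) = (-\kappa_2 t_2)^p$. This is a nonzero element
of $O^p$, contradicting (K2).
\end{proof}

\begin{rem}
For $n = 4$ the matrix $(\pi^1_{ij})$ has Pfaffian $\kappa_4 t_2^p$. So in
every characteristic $p$ there is a symplectic structure on the torus
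$\mathbb{G}_{\mathrm{m}}^4$ that has no deformation quantization.
\end{rem}

\begin{proof}[Proof of Theorem \textup{\ref{thmC}}]
By Proposition \ref{prop:pos} it remains to treat the case where (i) fails.
Then $\K$ maps to an algebraically closed field $\Bbbk$ of characteristic
$p \leq m-1$. Consider $C := \Bbbk[[\bt]][\hbar]/(\hbar^N)$ and
$\fa := (\hbar)$. A quantization $\omega'$ of $\hbar \pi$ remains an MC
solution after inverting the $t_i$, and so gives a deformation of $\pi$
modulo $\hbar^N$.

For $N = p+2 \leq m+1$, Proposition \ref{prop:noquant} shows that
$\hbar \pi^1$ has no quantization. So (ii) fails. For $N = p+1 \leq m$ and
$\omega = \hbar \pi^0$, the function $t_1^p$ is a cocycle of degree $-1$ in
$\T(C)_{\omega}$. A map as in (iii) would send it to a central element
reducing to $t_1^p$. So (iii) fails, by Proposition \ref{prop:center}.
\end{proof}

\begin{cor} \label{cor:sharp}
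Let $n \geq 2$. No morphism $F : \QS \to \QG$ over $\Q_p$ with linear term
$\iota$ has all of $F_1, \ldots, F_p$ defined over $\Z_p$.
\end{cor}

\begin{proof}
Suppose $F$ does. In arity $p+1$, equation (\ref{eq:mor}) reads
$\d F_{p+1} = e$, where $e$ is defined over $\Z_p$. By (\ref{eq:contr}) we
have $e = \d h e$. So $F_1 + \cdots + F_p + he$ satisfies the hypothesis of
Lemma \ref{lem:trunc}, with $R_0 = \Z_p$ and $m = p+1$. Then condition
(iii) holds for $\K = \Z_p$ and $m = p+1$, although $p!$ is not invertible.
This contradicts Theorem \ref{thmC}.
\end{proof}

\end{document}
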